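\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\rd}{{\rm d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bT}{{\mathbb T}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cN}{{\cal N}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\ba}{{\boldsymbol\alpha}}
\newcommand{\bb}{{\boldsymbol\beta}}
\newcommand{\br}{{\bf r}}
\newcommand{\vac}{{\bf 1}}
\newcommand{\dG}{{\rm d}\Gamma}
\newcommand{\re}{{\rm Re}\,}

\begin{document}

\title{Rigorous Derivation of the Linearized Quantum Boltzmann Equation\\ for an Interacting Bose Gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
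\maketitle

\begin{abstract}
Let bosons on $\bZ^d$, $d\ge3$, interact through an on-site repulsion of strength $\lambda$, and let the gas be in thermal equilibrium at an arbitrary positive temperature and an arbitrary fugacity $z<1$. We take the thermodynamic limit at fixed $\lambda$ and then observe the gas on space and time scales of order $\lambda^{-2}$. We prove that, as $\lambda\to0$, the time correlations of the phase space density are governed by the linearized Boltzmann-Nordheim equation, for all kinetic times. We also prove that one-particle excitations decay exponentially, at the rate given by the golden rule. The dynamics is the exact many-body Schr\"odinger evolution, without noise, disorder or any hypothesis on the state at positive times. The proof replaces the expansion in Feynman graphs by a smoothing estimate for the interacting evolution of Wick polynomials.
\end{abstract}

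\section{Introduction}

We study a gas of bosons in a cube $\Lambda\subset\bZ^d$, $d\ge3$, with the Bose-Hubbard Hamiltonian
\begin{equation}\label{eq:H}
H_\Lambda=\sum_{x,y\in\Lambda}(-\Delta)(x,y)\,a_x^*a_y+\frac\lambda2\sum_{x\in\Lambda}a_x^*a_x^*a_xa_x,\qquad\lambda>0 .
\end{equation}
Here $a_x^*,a_x$ obey the canonical commutation relations and $\Delta$ is the Laplacian of $\bZ^d$. The dispersion relation is $\omega(k)=2\sum_j(1-\cos k_j)$, and $\rd k$ denotes the normalized measure on $\bT^d=(\bR/2\pi\bZ)^d$. Our aim is to derive the irreversible effect of collisions from the reversible evolution generated by (\ref{eq:H}).

For small $\lambda$, the mean free time and the mean free path are of order $\lambda^{-2}$. In the variables $\tau=\lambda^2t$ and $X=\lambda^2x$, the phase space density $f(\tau,X,k)$ is expected to solve the equation of Nordheim \cite{N} and of Uehling and Uhlenbeck \cite{UU},
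\begin{equation}\label{eq:BN}
\partial_\tau f_1+\nabla\omega(k_1)\cdot\nabla_Xf_1=4\pi\int\rd k_2\rd k_3\,\delta(\Omega)\big[f_3f_4(1+f_1)(1+f_2)-f_1f_2(1+f_3)(1+f_4)\big].
\end{equation}
An index $j$ indicates evaluation at $k_j$, and
\[
k_4=k_1+k_2-k_3,\qquad\Omega=\omega_1+\omega_2-\omega_3-\omega_4 .
\]
For $\beta\ge0$ and $0<z<1$, the Bose-Einstein distribution $\gamma(k)=(z^{-1}e^{\beta\omega(k)}-1)^{-1}$ is a stationary solution. Writing $f=\gamma+\gamma(1+\gamma)h$ and keeping the terms linear in $h$, one finds
\begin{equation}\label{eq:lin}
\partial_\tau h+\nabla\omega\cdot\nabla_Xh=-\cL h,
\end{equation}
with the linearized collision operator
\begin{equation}\label{eq:L}
(\cL h)(k_1)=\frac{4\pi}{1+\gamma_1}\int\rd k_2\rd k_3\,\delta(\Omega)\,\gamma_2(1+\gamma_3)(1+\gamma_4)\,(h_1+h_2-h_3-h_4).
\end{equation}
This operator is non-negative, and it is the starting point of the kinetic theory of transport coefficients.

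Our main result is that (\ref{eq:lin}) follows from the Schr\"odinger equation. We consider the Gibbs state of the interacting Hamiltonian and the fluctuations of the Wigner function in this state. We let $\Lambda\nearrow\bZ^d$ first and $\lambda\to0$ afterwards. Then the covariance of the fluctuations at times $0$ and $\tau/\lambda^2$ converges to the solution of (\ref{eq:lin}), for every $\tau>0$.

\medskip

The many-body dynamics of bosons is well understood when collisions only renormalize a mean field. Erd\H os, Schlein and Yau derived the Gross-Pitaevskii equation for a condensate, first for weak and then for arbitrarily large repulsive potentials \cite{ESY10,ESY09}, and their theorem has been refined in many ways, see for example \cite{P,BS}. In that regime almost all particles stay in one orbital, and the limiting equation is Hamiltonian. The other basic problem in the derivation of effective equations for quantum gases is the kinetic regime, in which every particle is scattered and entropy is produced.

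For interacting quantum particles this problem has largely remained open. Hugenholtz \cite{H} and Ho and Landau \cite{HL} studied the perturbation series for lattice fermions. Erd\H os, Salmhofer and Yau \cite{ESaY} obtained the quantum Boltzmann equation from an unproved hypothesis of restricted quasi-freeness. Benedetto, Castella, Esposito and Pulvirenti \cite{BCEP} proved convergence term by term, without control of the remainder. Chen and Hott \cite{CH} identified Boltzmann terms as small corrections to the fluctuation dynamics around a condensate. Complete derivations are known for the linear Boltzmann equation of one particle in a random environment \cite{Sp,EY}.

The works closest to ours are those of Lukkarinen and Spohn. In \cite{LS09} they discuss the kinetic limit of equilibrium time correlations for weakly interacting quantum lattice gases. In \cite{LS11} they prove the damping of the two-point function for the classical nonlinear Schr\"odinger equation on $\bZ^d$, for $d\ge4$ and short kinetic times. For classical waves, Deng and Hani later derived the nonlinear kinetic equation \cite{DH}. Their method controls the remainder separately for each realization of the initial data, a step that has no evident analogue for non-commuting fields. For classical hard spheres, the counterpart of our theorem is due to van Beijeren, Lanford, Lebowitz and Spohn for short times \cite{BLLS}, and to Bodineau, Gallagher, Saint-Raymond and Simonella for all times \cite{BGSS}.

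To our knowledge, Theorem \ref{thm:main} is the first unconditional derivation of a Boltzmann equation, with its gain and loss terms, for a translation invariant interacting quantum gas in fixed dimension and in the thermodynamic limit. We do not derive the nonlinear equation (\ref{eq:BN}), and we treat neither the condensed phase nor the low density limit at fixed potential.

\section{Resolution of the remainder problem}

The main difficulty in kinetic limits is to control the error of an approximate solution. The interaction has size $\lambda$ and acts for a time $\lambda^{-2}$, so the Duhamel formula and unitarity lose a factor $\lambda^{-1}$. In \cite{EY,LS11} this loss is compensated by expanding to an order that grows as $\lambda\to0$ and by classifying all Feynman graphs up to that order. We remove the loss by an a-priori estimate.

We work in the Heisenberg picture and expand observables in Wick polynomials of the interacting Gibbs state, as done for classical fields in \cite{LM}. A Wick polynomial of degree $n$ is regarded as a vector with $n$ \emph{legs} in an auxiliary Fock space. The commutator with the Hamiltonian then becomes
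\[
L=L_0+\lambda(L_++L_\circ+L_-)+O(\lambda^2),
\]
apart from a conserved charge. Here $L_0$ moves the legs freely, $L_+$ splits one leg into three, $L_\circ$ scatters two legs, and $L_-$ merges three legs into one. Such gradings of a generator are familiar from stochastic particle systems \cite{LQSY,GP}.

In dimension $d\ge3$, three free legs spend a bounded time at a common point. This is a smoothing estimate in the sense of Kato \cite{K}. Our first main step is to prove that the interacting evolution obeys a similar estimate up to the kinetic time, with only a logarithmic loss. Consequently an error term that creates three legs has to be small only in $L^2(\rd t)$ rather than in $L^1(\rd t)$. This gains the missing factor $\lambda$.

The second step is the construction of an approximate solution. We let the two-leg component evolve by the linearized Boltzmann equation, and we generate the higher components by repeated splitting, with a damping on each leg. Legs separate after a splitting and do not meet again. We prove this by induction on the number of legs, commuting annihilation operators through $L_+$. It follows that $L_-$ only undoes the last splitting, which gives the golden rule. By detailed balance, the norm lost by one component is the norm gained by the next. The number of legs therefore grows like a branching process, and all its moments stay finite on every kinetic time interval. This is the reason why the time need not be small.

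\medskip

{\it Notation.} We write $\la t\ra=(1+t^2)^{1/2}$ and $\ell=\log(1/\lambda)$. The coupling $\lambda$ is always assumed to be sufficiently small. We fix $\tau_0>0$ and put $T=\tau_0\lambda^{-2}$. Constants $C$ may depend on $d,\beta,z,\tau_0$ and on the test functions, but not on $\lambda$ or $\Lambda$. A Fourier multiplier and its convolution kernel are denoted by the same letter. The symbol $\delta(\Omega)$ means $(2\pi)^{-1}\int_\bR\rd s\,e^{is\Omega}$, with the momentum integrals performed first. Section \ref{sec:coll} shows that these integrals converge.

\section{Main Theorem}

Fix $\beta\ge0$ and $0<z<1$. With the particle number operator $N_\Lambda$, we define
\[
\la A\ra_\Lambda=\frac{{\rm Tr}\;z^{N_\Lambda}e^{-\beta H_\Lambda}A}{{\rm Tr}\;z^{N_\Lambda}e^{-\beta H_\Lambda}},\qquad A_t=e^{itH_\Lambda}Ae^{-itH_\Lambda}.
\]
A \emph{test function} is a function $g\in L^2(\bR^d\times\bT^d)$ whose Fourier transform $\hat g(\xi,k)=\int\rd X\,e^{-i\xi\cdot X}g(X,k)$ vanishes for $\xi$ outside a compact set. The fluctuation of the Wigner function, tested against $g$, is
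\begin{equation}\label{eq:zeta}
\zeta(g)=\lambda^d\sum_{x,y\in\Lambda}g^\lambda(x,y)\big(a_x^*a_y-\la a_x^*a_y\ra_\Lambda\big),\qquad g^\lambda(x,y)=\int\rd k\,g(\lambda^2y,k)e^{ik\cdot(x-y)} .
\end{equation}
The factor $\lambda^d$ is the central limit normalization for a volume $\lambda^{-2d}$. We use the scalar product $(g',g)_\gamma=\int\rd X\rd k\,\gamma(1+\gamma)\,\overline{g'}g$.

\begin{theorem}\label{thm:main}
Let $d\ge3$, $\beta\ge0$ and $0<z<1$. For all test functions $g,g'$ and every $\tau_0>0$,
\begin{equation}\label{eq:main}
\lim_{\lambda\to0}\;\sup_{0\le\tau\le\tau_0}\;\limsup_{\Lambda\nearrow\bZ^d}\Big|\big\la\zeta(g')^*\,\zeta(g)_{\tau/\lambda^2}\big\ra_\Lambda-\big(g',e^{\tau(\nabla\omega\cdot\nabla_X-\cL)}g\big)_\gamma\Big|=0 .
\end{equation}
\end{theorem}

{\it Remark.} The operator $\cL$ is bounded and self-adjoint with respect to $(\cdot,\cdot)_\gamma$. The limit in (\ref{eq:main}) therefore equals $(h_\tau,g)_\gamma$, where $h_\tau$ solves (\ref{eq:lin}) with $h_0=g'$.

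\medskip

The same proof gives the lifetime of a one-particle excitation. Put
\begin{equation}\label{eq:Theta}
\Theta(1,2;3)=(1+\gamma_1)(1+\gamma_2)\gamma_3-\gamma_1\gamma_2(1+\gamma_3),
\end{equation}
and define the self-energy
\begin{equation}\label{eq:Sigma}
\Sigma(k)=2\int_0^\infty\rd s\int\rd k_1\rd k_2\;\Theta(1,2;3)\,e^{is(\omega_1+\omega_2-\omega_3-\omega(k))},\qquad k_3=k_1+k_2-k .
\end{equation}
This function is continuous, and $\re\Sigma\ge0$. Let $\rho_\lambda=\lim_\Lambda\la a_0^*a_0\ra_\Lambda$ be the density of the interacting gas, and let $a^*(f)=\sum_{x\in\Lambda}f(x)a_x^*$.

\begin{theorem}\label{thm:main2}
Under the same assumptions, with $t=\tau/\lambda^2$,
\[
\lim_{\lambda\to0}\;\limsup_{\Lambda\nearrow\bZ^d}\Big|\big\la a(f')\,a^*(f)_t\big\ra_\Lambda-\big\la f',(1+\gamma)\,e^{it(\omega+2\lambda\rho_\lambda)}e^{-\tau\Sigma}f\big\ra\Big|=0,
\]
uniformly in $\tau\in[0,\tau_0]$ and in $f,f'$ in the unit ball of $\ell^2(\bZ^d)$.
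\end{theorem}

{\it Remark.} This is the quantum counterpart of the main theorem of \cite{LS11}. It includes $d=3$ and all kinetic times.

\section{Proof of the main theorem}\label{sec:outline}

We prove both theorems together, using three propositions that are established in the later sections. We begin with the space in which the proof takes place.

Let $\gamma_\lambda(x-y)=\lim_\Lambda\la a_x^*a_y\ra_\Lambda$. By Lemma \ref{lm:cluster}, this limit exists, is real and even, and satisfies
\begin{equation}\label{eq:gl}
\|\gamma_\lambda-\gamma\|_{\ell^1}\le C\lambda,\qquad\sum_x|x|\,|\gamma_\lambda(x)|\le C .
\end{equation}
The multiplier $\gamma$ is smooth and strictly positive. By the holomorphic functional calculus in the algebra $\ell^1$, the powers of $\gamma_\lambda$ and of $1+\gamma_\lambda$ with exponents $\pm1/2$ have kernels bounded in $\ell^1$, uniformly in $\lambda$.

Let $\fh=\ell^2(\bZ^d)\oplus\ell^2(\bZ^d)$, with the scalar product
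\[
\la(u,v),(u',v')\ra_\fh=\la u,(1+\gamma_\lambda)u'\ra+\la v,\gamma_\lambda v'\ra .
\]
Let $\cF$ be the bosonic Fock space over $\fh$, with vacuum $\vac$ and creation operators $b^*(\cdot)$. Its particles are called legs, and they have type $+$ or $-$ according to the two summands of $\fh$. We write $\cN$ for the number of legs, $Q$ for the number of $+$ legs minus the number of $-$ legs, and $\Pi_n$ for the projection onto $\cF_{\le n}=\{\cN\le n\}$. The free generator is $L_0=\dG(h)$, where $h=\omega\oplus(-\omega)$.

The vectors $e_{(x,+)}=((1+\gamma_\lambda)^{-1/2}\delta_x,0)$ and $e_{(x,-)}=(0,\gamma_\lambda^{-1/2}\delta_x)$ form an orthonormal basis of $\fh$. We set $b_\alpha=b(e_\alpha)$, and $\alpha+x$ denotes the translate of the index $\alpha$. For a list $\ba=(\alpha_1,\dots,\alpha_j)$, of length $|\ba|=j$, we define
\[
B_\ba\Phi=\big(b_{\alpha_1+x}\cdots b_{\alpha_j+x}\Phi\big)_{x\in\bZ^d}\in\ell^2(\bZ^d;\cF).
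\]
Then $\|B_\ba\Pi_n\|\le n^{j/2}$. For $j,k\ge1$, a \emph{vertex of type $(j,k)$ and size at most $M$} is an operator
\[
A=\sum_{|\ba|=j,\,|\bb|=k}c(\ba,\bb)\,B_\ba^*B_\bb,\qquad\sum|c(\ba,\bb)|\le M .
\]
It satisfies $\|A\Pi_n\|\le M(n+j)^{(j+k)/2}$. All our estimates will be uniform in the lists $\ba,\bb$.

For a test function $g$, let $\Phi_\lambda(g)=\lambda^d\sum_{x,y}g^\lambda(x,y)\,b^*(\delta_x,0)\,b^*(0,\delta_y)\vac$. By Poisson summation, its kernel in momentum space is
\begin{equation}\label{eq:fiber}
\psi(k,k-\lambda^2\xi)=\lambda^{-d}\hat g(\xi,k).
\end{equation}
Hence $\|\Phi_\lambda(g)\|\le C\|g\|_2$ and $\la\Phi_\lambda(g'),\Phi_\lambda(g)\ra\to(g',g)_\gamma$, uniformly for bounded families with a common compact support in $\xi$.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:main2}]
{\it Step 1. Reduction to Fock space.} The following is proved in Section \ref{sec:wick}.

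\begin{proposition}\label{prop:wick}
There are linear maps $J_\Lambda$ from the finite-leg vectors of $\cF$ to the polynomials in $a_x,a_x^*$, with $J_\Lambda\Phi_\lambda(g)=\zeta(g)$ and $J_\Lambda b^*(f,0)\vac=a^*(f)$, such that the following holds for $\Phi,\Phi'\in\cF_{\le n}$ and $n\le5\ell$.
\begin{itemize}
\item[i)] $\la(J_\Lambda\Phi)^*J_\Lambda\Phi'\ra_\Lambda\to\la\Phi,G\Phi'\ra$ as $\Lambda\nearrow\bZ^d$, and $\|\Pi_n(G-1)\Pi_n\|\le C\lambda n^2$.
\item[ii)] $[H_\Lambda,J_\Lambda\Phi]-J_\Lambda(L+2\lambda\rho_\lambda Q)\Phi\to0$ in the norm $\la A^*A\ra_\Lambda^{1/2}$, where
\[
L=L_0+\lambda L_1+\lambda^2R,\qquad L_1=L_++L_\circ+L_- .
\]
The operators $L_+,L_\circ,L_-$ are vertices of types $(3,1),(2,2),(1,3)$ and of size at most $C$. The operator $R$ is a sum of vertices of types $(j,k)$, with $j\le2$ and $k\ge3$, of size at most $C^k\lambda^{(k-5)_+/2}$. In particular $\|R\Pi_n\|\le Cn^4$.
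\item[iii)] $Q$ commutes with $L$ and $G$, and $\la\Phi,GL\Phi'\ra=\la L\Phi,G\Phi'\ra$.
\end{itemize}
\end{proposition}

For $\Phi'\in\cF_{\le2}$ and $\Phi\in\cF_{\le5\ell}$ we define $W_t\Phi\in\cF_{\le2}$ by
\[
\la\Phi',W_t\Phi\ra=\lim_\Lambda\big\la(J_\Lambda\Phi')^*\,(J_\Lambda e^{-2i\lambda\rho_\lambda tQ}\Phi)_t\big\ra_\Lambda .
\]
Every sequence of cubes has a subsequence along which these limits exist, by separability and the Arzel\`a-Ascoli theorem. Our bounds do not depend on the subsequence. The invariance of the Gibbs state and Proposition \ref{prop:wick} give
\[
\|W_t\|\le2,\qquad W_0=\Pi_2G,\qquad W_t\Phi=W_0\Phi+i\int_0^t\rd s\,W_sL\Phi\quad(\Phi\in\cF_{\le5\ell-2}).
\]
Thus every absolutely continuous path $\Phi(s)$ in $\cF_{\le5\ell-2}$ satisfies
\begin{equation}\label{eq:duh}
W_u\Phi(t)-W_{u+t}\Phi(0)=\int_0^t\rd s\;W_{u+t-s}\big(\partial_s-iL\big)\Phi(s).
\end{equation}

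{\it Step 2. The a-priori estimate.} In Section \ref{sec:smooth} we prove

\begin{proposition}\label{prop:smooth}
There is $p>0$ such that, for $t\le T$, $|\ba|=3$ and $F\in L^2([0,t];\ell^2(\bZ^d;\cF_{\le\ell}))$,
\[
\Big\|\int_0^t\rd s\;W_{t-s}B_\ba^*F(s)\Big\|\le\ell^p\,\|F\|_{L^2}.
\]
\end{proposition}

{\it Step 3. The approximate solution.} There are two cases. For Theorem \ref{thm:main} we put $n_0=2$ and
\[
\Psi^{\rm kin}(t)=\Phi_\lambda(g_{\lambda^2t}),\qquad g_\tau=e^{\tau(\nabla\omega\cdot\nabla_X-\cL)}g .
\]
The support of $\hat g_\tau$ in $\xi$ does not grow. For Theorem \ref{thm:main2} we put $n_0=1$ and $\Psi^{\rm kin}(t)=b^*(e^{it\omega-\lambda^2t\Sigma}f,0)\vac$, with $\|f\|\le1$. In Section \ref{sec:appr} we prove

\begin{proposition}\label{prop:appr}
For every $\theta\in(0,1)$ there is a path $\Psi(t)\in\cF_{\le\ell}$, $0\le t\le T$, with $\Psi(0)=\Psi^{\rm kin}(0)$, $\|\Psi(t)\|\le C$ and $\|\Pi_2\Psi(t)-\Psi^{\rm kin}(t)\|\le C\theta$, such that
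\[
(\partial_t-iL)\Psi(t)=Y(t)+\sum_{|\ba|=3}B_\ba^*F_\ba(t).
\]
The functions $F_\ba$ take values in $\ell^2(\bZ^d;\cF_{\le\ell})$, and for every $p$,
\[
\limsup_{\lambda\to0}\int_0^T\rd t\,\|Y(t)\|\le C\theta,\qquad\lim_{\lambda\to0}\;\ell^p\sum_\ba\|F_\ba\|_{L^2}=0 .
\]
The constant $C$ is independent of $\theta$. For $n_0=1$ the limits are uniform in $f$.
\end{proposition}

{\it Step 4. Conclusion.} We apply (\ref{eq:duh}) to $\Psi$, with $u=0$. The contribution of $Y$ is bounded using $\|W_t\|\le2$, and that of the $F_\ba$ by Proposition \ref{prop:smooth}. Moreover $\|W_0\Psi(t)-\Pi_2\Psi(t)\|\le C\lambda\ell^2$. Therefore
\[
\limsup_{\lambda\to0}\;\sup_{t\le T}\big\|W_t\Psi^{\rm kin}(0)-\Psi^{\rm kin}(t)\big\|\le C\theta .
\]
The left side does not depend on $\theta$, so it vanishes. For $n_0=2$ we have $Q=0$, and the scalar product with $\Phi_\lambda(g')$ gives (\ref{eq:main}). For $n_0=1$ we have $Q=1$, and the scalar product with $b^*(f',0)\vac$ gives Theorem \ref{thm:main2}.
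\end{proof}

\section{Wick polynomials and their evolution}\label{sec:wick}

\begin{proof}[Proof of Proposition \ref{prop:wick}]
Let $u=(u_x)$ and $v=(v_x)$ be independent variables. We define the formal power series
\begin{equation}\label{eq:E}
E(u,v)=\exp\Big(\sum_{x\in\Lambda}u_xa_x^*\Big)\exp\Big(\sum_{x\in\Lambda}v_xa_x\Big),\qquad\kappa_\Lambda(u,v)=\log\la E(u,v)\ra_\Lambda .
\end{equation}
The map $J_\Lambda$ is determined, order by order, by
\[
J_\Lambda\,e^{b^*(u,v)}\vac=e^{-\kappa_\Lambda(u,v)}E(u,v).
\]
The terms of first and second order give the stated values of $J_\Lambda$.

On the exponential vector $e^{b^*(u,v)}\vac$, the derivative $\partial_{u_x}$ acts as the creation operator $b^*(\delta_x,0)$. Multiplication by $u_x$ acts as the annihilation operator $b((1+\gamma_\lambda)^{-1}\delta_x,0)$. The analogous statements hold for $v$. These operators are combinations of the $b_\alpha^*$, respectively the $b_\alpha$, with coefficients bounded in $\ell^1$. A differential operator with all derivatives on the right thus defines a normal ordered operator on $\cF$, which we denote by the same expression.

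Lemma \ref{lm:cluster} shows that $\kappa_\Lambda$ converges, coefficient by coefficient, to $\kappa=\sum_{m\ge1}\kappa_m$. Here $\kappa_m$ has degree $m$ in $u$ and degree $m$ in $v$. Its coefficients are translation invariant, and their $\ell^1$ norm per site is at most $C^m\lambda^{m-1}$. The coefficients of $\kappa_\Lambda$ have a common majorant with the same properties. In finite volume we shall therefore meet vertices whose coefficients depend on the summation variable $x$, are dominated, and converge for each $x$. Every vertex contains an annihilation operator, so such operators are bounded uniformly in $\Lambda$ and converge strongly on $\cF_{\le n}$. For this reason it is enough to compute with $\kappa$.

\medskip

i) By the commutation relations, $E(u,v)^*E(u',v')=e^{\la u,u'\ra}E(\bar v+u',\bar u+v')$. Hence the matrix element of $G$ between two exponential vectors is
\[
\exp\big(\la u,u'\ra+\kappa(\bar v+u',\bar u+v')-\kappa(\bar v,\bar u)-\kappa(u',v')\big).
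\]
The quadratic part of the exponent is $\la(u,v),(u',v')\ra_\fh$. Each of the other terms contains both a conjugated and a primed variable. Thus $G$ is the normal ordered exponential of a sum of vertices of types $(j,k)$, with $j+k=2m\ge4$ and total size at most $C^m\lambda^{m-1}$ for each $m$.

Between two projections $\Pi_n$, a normal ordered product of operators $B_{\ba_i}^*B_{\bb_i}$ has norm at most $\prod_in^{(|\ba_i|+|\bb_i|)/2}$. Consequently
\[
\|\Pi_n(G-1)\Pi_n\|\le\exp\Big(\sum_{m\ge2}C^m\lambda^{m-1}n^m\Big)-1\le C\lambda n^2 .
\]

ii) We have
\[
a_x^*E=\partial_{u_x}E,\qquad a_xE=(\partial_{v_x}+u_x)E,\qquad Ea_x=\partial_{v_x}E,\qquad Ea_x^*=(\partial_{u_x}+v_x)E .
\]
It follows that $[H_\Lambda,E]={\cal P}E$, where, with all sums over $\Lambda$,
\[
{\cal P}=\sum_{x,y}(-\Delta)(x,y)\big(u_y\partial_{u_x}-v_y\partial_{v_x}\big)+\lambda\sum_x\Big(u\,\partial_u^2\partial_v+\tfrac12u^2\partial_u^2-v\,\partial_v^2\partial_u-\tfrac12v^2\partial_v^2\Big)_x .
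\]
On $e^{-\kappa_\Lambda}E$ the commutator therefore acts as $e^{-\kappa_\Lambda}{\cal P}e^{\kappa_\Lambda}$. The part of this operator without derivatives is $e^{-\kappa_\Lambda}\la[H_\Lambda,E]\ra_\Lambda$, which is zero by stationarity. We list the remaining terms in the limit $\Lambda\nearrow\bZ^d$.

The kinetic term gives $L_0$. Next consider the interaction terms that involve $\kappa$ at most through $\kappa_1$. We have $\partial_v\kappa_1=U:=\gamma_\lambda u$, $\partial_u\kappa_1=V:=\gamma_\lambda v$ and $\partial_{u_x}\partial_{v_x}\kappa_1=\rho_\lambda$. The second derivative gives $2\lambda\rho_\lambda Q$. The other terms give $\lambda L_1$, with
\begin{equation}\label{eq:vert}
\begin{split}
L_+&=\sum_x\big(u\,\partial_u^2\partial_v-v\,\partial_v^2\partial_u\big)_x,\\
L_\circ&=\sum_x\Big((uU+\tfrac12u^2)\partial_u^2-(vV+\tfrac12v^2)\partial_v^2+2(uV-vU)\partial_u\partial_v\Big)_x,\\
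L_-&=\sum_x\Big((2uUV+u^2V-vU^2)\partial_u-(2vVU+v^2U-uV^2)\partial_v\Big)_x .
\end{split}
\end{equation}

All other terms contain a first or second derivative of some $\kappa_m$ with $m\ge2$, and they define $\lambda^2R$. Each has one or two creation operators. It has at least three annihilation operators, one from $\cal P$ and at least two from $\kappa_m$. A factor $\kappa_m$ carries $\lambda^{m-1}$ and raises the total number of operators by at most $2(m-1)$. A term of type $(j,k)$ thus carries at least the power $\max(2,(j+k)/2-1)$ of $\lambda$. This gives the stated size.

\medskip

iii) Every term above conserves $Q$. The symmetry of $L$ is the limit of the identity $\la[H_\Lambda,A^*A']\ra_\Lambda=0$, applied to $A=J_\Lambda\Phi$ and $A'=J_\Lambda\Phi'$.
\end{proof}

\section{Estimates for the free evolution}

Let $p_t$ be the convolution kernel of $e^{it\omega}$.

\begin{lemma}\label{lm:disp}
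For $d\ge3$,
\[
\|p_t\|_\infty\le C\la t\ra^{-1},\qquad\|p_t\|_4^2+\|p_t\|_3^3\le C\la t\ra^{-5/4},\qquad\|p_t\|_1\le C\la t\ra^{d+1}.
\]
\end{lemma}

\begin{proof}
The kernel $p_t$ is a product of $d$ one-dimensional kernels $q_t$. Van der Corput's lemma gives $\|q_t\|_\infty\le C\la t\ra^{-1/3}$. The Fourier transform of $|q_t|^2$ is the Bessel function $J_0(4t\sin(k/2))$, and $|J_0(s)|\le C\la s\ra^{-1/2}$. By Parseval's identity, $\|q_t\|_4^4\le C\la t\ra^{-1}\log(2+|t|)$. This proves the bound on $\|p_t\|_4^2$. Moreover $\|p_t\|_3^3\le\|p_t\|_2\|p_t\|_4^2=\|p_t\|_4^2$. The last bound follows by $d+1$ integrations by parts.
\end{proof}

We also need a damped evolution. Let $S=S_+\oplus S_-$ be a Fourier multiplier on $\fh$, given by trigonometric polynomials that do not depend on $\lambda$, with $\re S\ge0$. We define the contractions
\[
z_t=e^{t(ih-\lambda^2S)},\qquad Z(t)=e^{t(iL_0-\lambda^2\dG(S))},\qquad t\ge0 .
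\]
For $t\le2T$, the kernel of $e^{-\lambda^2tS}$ is bounded in $\ell^1$. The kernel of $z_t$ thus satisfies the bounds of Lemma \ref{lm:disp}, and the kernel of $z_t^*z_{t'}$ satisfies them with $t-t'$ in place of $t$. Constants that depend on $S$ are denoted by $C_S$.

\begin{lemma}\label{lm:free}
Let $j=3$ and $q=2$, or $j=2$ and $q=4/3$. Let $\cal X$ be a Hilbert space, $t\le T$ and $|\ba|=j$. Then every $F\in L^2([0,t];\ell^q(\bZ^d;{\cal X}))$ satisfies
\begin{equation}\label{eq:tens}
\Big\|\int_0^t\rd s\sum_xz_se_{\alpha_1+x}\otimes\dots\otimes z_se_{\alpha_j+x}\otimes F_x(s)\Big\|\le C_S\|F\|_{L^2\ell^q}.
\end{equation}
If $F_x(s)\in\cF_{\le n}\otimes{\cal X}$, then
\begin{equation}\label{eq:free}
\Big\|\int_0^t\rd s\,Z(s)B_\ba^*F(s)\Big\|\le C_S(n+j)^{j/2}\|F\|_{L^2\ell^q}.
\end{equation}
For $S=0$ the same bounds hold with the direction of time reversed.
\end{lemma}

\begin{proof}
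The square of the left side of (\ref{eq:tens}) is at most
\[
\int\rd s\rd s'\sum_{x,x'}|w_{s,s'}(x-x')|\,\|F_x(s)\|\,\|F_{x'}(s')\|,
\]
where $w_{s,s'}$ is a product of $j$ kernels of $z_s^*z_{s'}$. For $j=3$ we have $\|w_{s,s'}\|_1\le C_S\la s-s'\ra^{-5/4}$. For $j=2$ the same bound holds for $\|w_{s,s'}\|_2$. Young's inequality, first in $x$ and then in $s$, gives (\ref{eq:tens}).

Creating $j$ legs amounts to taking a tensor product, symmetrizing, and multiplying by a number not larger than $(n+j)^{j/2}$. Hence (\ref{eq:free}) follows from (\ref{eq:tens}) applied to $Z(s)F(s)$.
\end{proof}

\section{The a-priori smoothing estimate}\label{sec:smooth}

In this section $S=0$. We first treat the truncated evolution
\[
U_n(t)=\exp\big(it(L_0+\lambda\Pi_nL_1\Pi_n)\big)\quad\text{on }\cF_{\le n},
\]
on time intervals that are logarithmically shorter than the kinetic time.

\begin{lemma}\label{lm:trunc}
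Let $T_0=\lambda^{-2}\ell^{-p_0}$, with $p_0$ sufficiently large. For $n\le4\ell$ and $0\le t\le T_0$ we have $\|U_n(t)\|\le2$. If $|\ba|=3$ and $F$ takes values in $\ell^2(\bZ^d;\cF_{\le n-3})$, then
\begin{equation}\label{eq:trunc}
\Big\|\int_0^t\rd s\,U_n(t-s)B_\ba^*F(s)\Big\|\le Cn^{3/2}\|F\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
The vector $\Phi(t)=U_n(t)\Phi$ satisfies
\begin{equation}\label{eq:Un}
(\partial_t-iL)\Phi(t)=-i\lambda(1-\Pi_n)L_+\Phi(t)-i\lambda^2R\Phi(t).
\end{equation}
We differentiate $\la\Phi(t),G\Phi(t)\ra$. By Proposition \ref{prop:wick} iii), the term with $L$ does not contribute. In the term with $(1-\Pi_n)L_+$ we may replace $G$ by $G-1$, because $\Phi(t)\in\cF_{\le n}$. The derivative is therefore bounded by $C\lambda^2\ell^4\|\Phi(t)\|^2$. Gronwall's lemma gives $\|U_n(t)\|\le2$.

To prove (\ref{eq:trunc}) we argue by duality. Let $\Phi\in\cF_{\le n}$ be a unit vector, put $\Phi_t=U_n(t)^*\Phi$, and define
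\[
M=\sup_{|\ba|=3}\Big(\int_0^{T_0}\rd t\,\|B_\ba\Phi_t\|^2\Big)^{1/2}<\infty .
\]
We have to show that $M\le Cn^{3/2}$. Let $B(r)=e^{irL_0}B_\ba e^{-irL_0}$. This is again a product of three annihilation operators, so $B(r)\Pi_n=\Pi_{n-3}B(r)$. Differentiating $U_{n-3}(t-s)^*B(t-s)\Phi_s$ in $s$, we obtain
\begin{equation}\label{eq:Bphi}
B_\ba\Phi_t=U_{n-3}(t)^*B(t)\Phi-i\lambda\int_0^t\rd s\;U_{n-3}(t-s)^*\,\Pi_{n-3}\,[B(t-s),L_1^*]\,\Phi_s .
\end{equation}
By the dual form of (\ref{eq:free}), the first term has $L^2(\rd t)$ norm at most $Cn^{3/2}$.

The operator $L_1^*$ is a sum of vertices of types $(j,4-j)$, with $j=1,2,3$. By Wick's theorem, the component $x$ of $[B(r),L_1^*]$ is a summable combination of terms
\begin{equation}\label{eq:contr}
\sum_yw(x-y)\,(b_y^*)^{j-m}\,(b_y)^{4-j}\,(b_x(r))^{3-m},\qquad1\le m\le j .
\end{equation}
Here $m$ is the number of contractions, $w$ is a product of $m$ translates of $p_{\pm r}$, and $b_x(r)$ is one of the factors of $B(r)$. We have suppressed the types of the legs and their fixed displacements. There are four cases.

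\begin{itemize}
\item[a)] $m<j$. The sum over $y$ contains creation and annihilation operators, so its norm is at most $Cn^2\|w\|_\infty$. Since $m\le2$, a factor $b_x(r)$ remains, and it makes the result square summable in $x$. The norm of (\ref{eq:contr}), as a map into $\ell^2(\bZ^d;\cF)$, is at most $Cn^3\la r\ra^{-1}$.
\item[b)] $m=j=3$. By Young's inequality, the norm is at most $n^{1/2}\|w\|_1\le Cn^{1/2}\la r\ra^{-5/4}$.
\item[c)] $m=j=2$. By the Schwarz inequality in $y$, the norm is at most $n^{3/2}\|w\|_2\le Cn^{3/2}\la r\ra^{-5/4}$.
\item[d)] $m=j=1$. We regard $y$ as the position of an additional leg. Applied to $\Phi_s$, the term (\ref{eq:contr}) is the component along $e_{\alpha_1+x}\otimes e_{\alpha_2+x}\otimes e_{\alpha_3+x}$ of the free evolution, over the time $r$, of
\[
\sum_{y,\alpha,\alpha'}e_{\beta+y}\otimes e_\alpha\otimes e_{\alpha'}\otimes b_\alpha b_{\alpha'}(B_{\ba'}\Phi_s)_y .
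\]
Here $\beta$ and the list $\ba'$, of length three, come from the vertex. This vector has norm at most $n\|B_{\ba'}\Phi_s\|$. By the dual form of (\ref{eq:tens}), the $L^2(\rd r)$ norm of the term is at most $Cn\|B_{\ba'}\Phi_s\|$.
\end{itemize}

For each $t$, the cases a)--c) contribute at most $C\lambda n^3\ell$ to (\ref{eq:Bphi}). By Minkowski's inequality, case d) contributes at most
\[
C\lambda n\sup_{\ba'}\int_0^{T_0}\rd s\,\|B_{\ba'}\Phi_s\|\le C\lambda nT_0^{1/2}M
\]
to the $L^2(\rd t)$ norm. Altogether,
\[
M\le Cn^{3/2}+C\lambda T_0^{1/2}\big(n^3\ell+nM\big).
\]
Since $\lambda T_0^{1/2}=\ell^{-p_0/2}$, the claim follows for large $p_0$.
\end{proof}

The error caused by the truncation is again a source that creates three legs. We can therefore remove the truncation by iteration.

\begin{proof}[Proof of Proposition \ref{prop:smooth}]
Let $\nu(n)$ be the best constant in the inequality
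\[
\Big\|\int_0^t\rd s\,W_{u+t-s}B_\ba^*F(s)\Big\|\le\nu(n)\|F\|_{L^2},
\]
for all $u\ge0$, $t\le T_0$, $|\ba|=3$ and all $F$ with values in $\ell^2(\bZ^d;\cF_{\le n})$. For $n\le4\ell$ we have the crude bound $\nu(n)\le C\ell^{3/2}T_0^{1/2}\le C\lambda^{-1}\ell^{3/2}$.

Let $n+3\le4\ell$, and put $\Phi(t)=\int_0^t\rd s\,U_{n+3}(t-s)B_\ba^*F(s)$. By Lemma \ref{lm:trunc}, $\|\Phi(t)\|\le C\ell^{3/2}\|F\|_{L^2}$. As in (\ref{eq:Un}),
\[
B_\ba^*F=(\partial_t-iL)\Phi+i\lambda^2R\Phi+i\lambda(1-\Pi_{n+3})L_+\Phi .
\]
We insert this identity into the integral that defines $\nu(n)$. By (\ref{eq:duh}), the first term gives $W_u\Phi(t)$. The second term gives at most $C\lambda^2T_0\ell^4\sup_s\|\Phi(s)\|$. The third term is a summable combination of sources $B_{\ba'}^*F'$, where $F'=\lambda(1-\Pi_n)B_\bb\Phi$ and $|\bb|=1$. The function $F'$ takes values in $\ell^2(\bZ^d;\cF_{\le n+2})$, and $\|F'\|_{L^2}\le C\lambda T_0^{1/2}\ell^2\|F\|_{L^2}$. For large $p_0$ we conclude that
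\[
\nu(n)\le C\ell^{3/2}+e^{-1}\nu(n+2).
\]

We start at $n=\lfloor\ell\rfloor$, iterate $\lceil\ell\rceil$ times, and then use the crude bound. Since $e^{-\ell}=\lambda$, this gives $\nu(\lfloor\ell\rfloor)\le C\ell^{3/2}$. Finally, $[0,T]$ is covered by at most $1+\tau_0\ell^{p_0}$ intervals of length $T_0$, and we add their contributions.
\end{proof}

\section{The collision operator}\label{sec:coll}

We now compute the effect of one splitting followed by one merging. For $A=L_-$ or $A=L_+^*$, define the operator on the one-leg space
\begin{equation}\label{eq:SA}
\Sigma_A=\int_0^\infty\rd s\;A\,e^{isL_0}L_+e^{-isL_0}\big|_\fh .
\end{equation}
We also define
\[
(\cL_sg)(k_1)=4\int\rd k_2\rd k_3\,\cos(s\Omega)\,\Theta(3,4;2)\,(g_1+g_2-g_3-g_4).
\]

\begin{lemma}\label{lm:coll}
\begin{itemize}
\item[i)] The function $\Sigma$ is continuous, and $\re\Sigma\ge0$. The operators $\Sigma_A$ are Fourier multipliers. As $\lambda\to0$, uniformly in $k$,
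\[
\Sigma_{L_-}\to\Sigma\oplus\overline\Sigma,\qquad\re\Sigma_{L_+^*}\to\re\Sigma\oplus\re\Sigma .
\]
\item[ii)] On $L^2(\bT^d)$ we have $\|\cL_s\|\le C\la s\ra^{-5/4}$ and $\cL=\int_0^\infty\rd s\,\cL_s$.
\item[iii)] For every test function $g$ and every fixed $s$, as $\lambda\to0$,
\[
\|L_-e^{isL_0}L_+\Phi_\lambda(g)-\Phi_\lambda(\cL_sg)\|\to0 .
\]
\item[iv)] With a constant depending only on the support of $\hat g$ in $\xi$,
\[
\|L_\circ\Phi_\lambda(g)\|\le C\lambda^2\|g\|_2,\qquad\|iL_0\Phi_\lambda(g)-\lambda^2\Phi_\lambda(\nabla\omega\cdot\nabla_Xg)\|\le C\lambda^4\|g\|_2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Put $b_+^*(k)=\sum_xe^{ik\cdot x}b^*(\delta_x,0)$ and $b_-^*(k)=\sum_xe^{-ik\cdot x}b^*(0,\delta_x)$. Let $\Theta_\lambda$ be (\ref{eq:Theta}) with $\gamma_\lambda$ in place of $\gamma$. By (\ref{eq:vert}), the vertices act as follows.
\begin{itemize}
\item $L_+$ replaces $b_\pm^*(k)$ by $\pm\int\rd k_1\rd k_2\,b_\pm^*(k_1)b_\pm^*(k_2)b_\mp^*(k_1+k_2-k)$.
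\item $L_-$ replaces an ordered pair $b_\pm^*(k_1)b_\pm^*(k_2)$ together with a leg $b_\mp^*(k_3)$ by the single leg $\pm\Theta_\lambda(1,2;3)\,b_\pm^*(k_1+k_2-k_3)$.
\end{itemize}
For the second rule, note that $\Theta(1,2;3)=(\gamma_1+\gamma_2)\gamma_3+\gamma_3-\gamma_1\gamma_2$.

i) On $+$ legs, $\Sigma_{L_-}$ is given by (\ref{eq:Sigma}) with $\Theta_\lambda$ in place of $\Theta$. On $-$ legs it is the complex conjugate. The multiplier $\Sigma_{L_+^*}$ is given by the same expressions, with $\Theta_\lambda$ replaced by the ratio of the weights in the scalar product. This ratio is
\begin{equation}\label{eq:weights}
\frac{(1+\gamma_1)(1+\gamma_2)\gamma_3}{1+\gamma(k)}\quad\text{on $+$ legs},\qquad\frac{\gamma_1\gamma_2(1+\gamma_3)}{\gamma(k)}\quad\text{on $-$ legs},
\end{equation}
evaluated with $\gamma_\lambda$. At fixed $s$, each momentum integral is a sum of Fourier transforms of products of three kernels $p_{\pm s}*m$, with $m\in\ell^1$. By Lemma \ref{lm:disp} it is bounded by $C\la s\ra^{-5/4}$. By (\ref{eq:gl}), replacing $\gamma_\lambda$ by $\gamma$ costs $C\lambda\la s\ra^{-5/4}$. This proves the continuity of $\Sigma$ and the convergence of $\Sigma_{L_-}$.

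The real parts are given by integrals over all $s\in\bR$. Since $\gamma/(1+\gamma)=ze^{-\beta\omega}$, each expression in (\ref{eq:weights}) differs from $\Theta(1,2;3)$ by a smooth function times $\omega_1+\omega_2-\omega_3-\omega(k)$. This is detailed balance. Expanding the smooth function in a Fourier series, we see that the difference contributes the $s$-derivative of a function bounded by $C\la s\ra^{-5/4}$. Its integral over $\bR$ is zero. This proves the convergence of $\re\Sigma_{L_+^*}$. It also gives $\re\Sigma\ge0$, since the weights (\ref{eq:weights}) and the Fourier transform of $e^{-\eta|s|}$, $\eta>0$, are positive.

ii) The term with $g_1$ is a multiplier, and it is bounded as in i). The other three terms are integral operators. Up to bounded factors, their kernels are sums of Fourier transforms of products of two kernels $p_{\pm s}*m$. Their Hilbert-Schmidt norms are thus at most $C\|p_s\|_4^2$. Finally, detailed balance allows us to replace $\Theta(3,4;2)$ by $\gamma_2(1+\gamma_3)(1+\gamma_4)/(1+\gamma_1)$ in $\int_0^\infty\rd s\,\cL_s$. This gives (\ref{eq:L}).

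iii) The operator $L_-e^{isL_0}L_+$ conserves the momentum $q=k-k'$ of a two-leg kernel $\psi(k,k')$. By the two rules, it acts on $k\mapsto\psi(k,k-q)$ as the sum of a multiplier and an integral operator. Both have continuous kernels, which converge uniformly as $(q,\lambda)\to0$. In view of (\ref{eq:fiber}), it is enough to identify the limit.

At $q=0$, the operator $e^{isL_0}L_+$ maps the function $g(k)$ to the four-leg kernel $-\frac12e^{is\Omega}Dg$, where $Dg=g_1+g_2-g_3-g_4$. This kernel multiplies $b_+^*(k_1)b_+^*(k_2)b_-^*(k_3)b_-^*(k_4)\vac$. Each of the two kinds of merging can be done in four ways. The result at momentum $k$ is
\[
-2\int_{k_4=k}e^{is\Omega}\,\Theta(1,2;3)\,Dg+2\int_{k_2=k}e^{is\Omega}\,\Theta(3,4;1)\,Dg .
\]
In the first integral we exchange $(k_1,k_2)$ with $(k_3,k_4)$, which reverses the signs of $\Omega$ and $Dg$. After exchanging $k_1$ with $k_2$ in both integrals, the sum is $(\cL_sg)(k)$.

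iv) Only the last term of $L_\circ$ in (\ref{eq:vert}) acts on $\Phi_\lambda(g)$. It contains the factor $\gamma_\lambda(k-q)-\gamma_\lambda(k)$, with $|q|\le C\lambda^2$, and this is $O(\lambda^2)$ by (\ref{eq:gl}). The second bound follows from $\omega(k)-\omega(k-\lambda^2\xi)=\lambda^2\xi\cdot\nabla\omega(k)+O(\lambda^4)$.
\end{proof}

Symmetrizing (\ref{eq:L}) with the help of detailed balance, we also obtain the self-adjointness and positivity of $\cL$ mentioned earlier:
\[
(g',\cL g)_\gamma=\pi\int\rd X\rd k_1\rd k_2\rd k_3\,\delta(\Omega)\,\gamma_1\gamma_2(1+\gamma_3)(1+\gamma_4)\,\overline{Dg'}\,Dg .
\]

\section{Construction of the approximate solution}\label{sec:appr}

Fix $\theta\in(0,1)$. We approximate $\Sigma\oplus\overline\Sigma$ uniformly, within $\theta/4$, by trigonometric polynomials, and we add $\theta/2$. This defines a multiplier $S$ with $\re S\ge0$. By Lemma \ref{lm:coll}, for small $\lambda$,
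\begin{equation}\label{eq:S}
\|S-\Sigma_{L_-}\|\le\theta,\qquad\re S\ge\re\Sigma_{L_+^*}.
\end{equation}
We use this $S$ in the definitions of $z_t$ and $Z(t)$.

Let $K$ be the smallest integer with $K\ge\sqrt\ell$ that has the parity of $n_0$. If $n_0=2$ we put $\Psi_2(t)=\Psi^{\rm kin}(t)$. If $n_0=1$ we put $\Psi_1(t)=Z(t)\Psi^{\rm kin}(0)$, which is within $C\theta$ of $\Psi^{\rm kin}(t)$. For $n=n_0,n_0+2,\dots,K$ we define
\begin{equation}\label{eq:hier}
\Psi_{n+2}(t)=i\lambda\int_0^t\rd s\;Z(s)L_+\Psi_n(t-s),\qquad\Psi(t)=\sum_{n\le K}\Psi_n(t).
\end{equation}
The vector $\Psi_n$ has exactly $n$ legs. The last one, $\Psi_{K+2}$, is not part of $\Psi$.

In this section $a\lesssim b$ means that $a\le C_S^K K^{CK}b$. Since $K$ is of order $\sqrt\ell$, this factor is $\lambda^{-o(1)}$. Every step of the inductions below multiplies the constants by at most $C_SK^C$, so the notation is uniform in $n\le K+2$. As a first example, (\ref{eq:free}) and $\lambda T^{1/2}\le C$ give $\|\Psi_n(t)\|\lesssim1$.

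\subsection{Legs do not meet again}

For $\br=(r_1,\dots,r_j)$, let
\[
B_\ba(\br)\Phi=\big(b(z_{r_1}^*e_{\alpha_1+x})\cdots b(z_{r_j}^*e_{\alpha_j+x})\Phi\big)_{x\in\bZ^d}.
\]
Then $\|B_\ba(\br)\Pi_n\|\le n^{j/2}$ and $B_\ba(\br)Z(s)=Z(s)B_\ba(\br+s)$, where $s$ is added to each $r_i$. We define
\[
D_n^j(r)=\sup\big\{\|B_\ba(\br)\Psi_n(t)\|:\ |\ba|=j,\ 0\le t\le T,\ r\le r_i\le2T-t\big\}.
\]
This is the amplitude for $j$ legs to be found together after a further time of at least $r$.

\begin{lemma}\label{lm:meet}
For $n\ge3$ and $0\le r\le2T$,
\[
D_n^2(r)\lesssim\lambda\la r\ra^{-1/8},\qquad D_n^3(r)\lesssim\lambda\la r\ra^{-1/4}.
\]
\end{lemma}

\begin{proof}
By (\ref{eq:hier}) and Wick's theorem,
\begin{equation}\label{eq:Em}
B_\ba(\br)\Psi_{n+2}(t)=i\lambda\sum_{m=0}^j\int_0^t\rd s\;Z(s)E_m(s)\Psi_n(t-s).
\end{equation}
Here $E_0(s)=L_+B_\ba(\br+s)$. For $m\ge1$, the component $x$ of $E_m(s)$ is a summable combination of terms
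\[
\sum_yw_s(x-y)\,(b_y^*)^{3-m}\,b_y\,(\tilde b_x)^{j-m},
\]
in the notation of (\ref{eq:contr}). The function $w_s$ is a product of $m$ translated kernels of the operators $z_{r_i+s}$, and the $\tilde b_x$ are factors of $B_\ba(\br+s)$. Let $I_m$ be the norm of the $m$-th term of (\ref{eq:Em}). We assume the lemma for $n$ if $n\ge3$, and we prove it for $n+2$.

\medskip

{\it No contraction.} If $n\le2$, then $B_\ba(\br+s)\Psi_n$ is zero or a multiple of the vacuum, and $I_0=0$. If $n\ge3$, we use (\ref{eq:free}) for the three legs created by $L_+$. It gives $I_0\lesssim\lambda\|D_n^j\|_{L^2(0,2T)}$. By the induction hypothesis and $\la r\ra\le C\lambda^{-2}$,
\begin{equation}\label{eq:I0}
I_0\lesssim\lambda^{5/4}\lesssim\lambda\la r\ra^{-1/8}\quad(j=2),\qquad I_0\lesssim\lambda^{3/2}\lesssim\lambda\la r\ra^{-1/4}\quad(j=3).
\end{equation}

{\it One contraction.} For each $x$ we use (\ref{eq:free}) for the two legs created at $y$. H\"older's inequality bounds the $\ell^{4/3}$ norm of the source by $\|w_s\|_4$ times an $\ell^2$ norm. Summing over $x$, we get
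\[
I_1^2\lesssim\lambda^2\int_0^t\rd s\,\la r+s\ra^{-5/4}\,\sup\sum_{x,y}\|b_y(\tilde b_x)^{j-1}\Psi_n(t-s)\|^2,
\]
where the supremum is over the suppressed indices. For $j=2$ this gives $I_1\lesssim\lambda\la r\ra^{-1/8}$. For $j=3$ the term vanishes if $n\le2$. If $n\ge3$, the sum over $x,y$ is at most $nD_n^2(0)^2$, so that $I_1\lesssim\lambda^2$.

\medskip

{\it Two contractions.} We have $\|w_s\|_2\le C_S\la r+s\ra^{-5/4}$. We use the inequality $\|\sum_yb_y^*\Phi_y\|^2\le n\sum_y\|\Phi_y\|^2$, valid for $\Phi_y\in\cF_{\le n-1}$. The square of the norm of a term of $E_2(s)\Psi_n$ is then at most
\[
n\sum_{y'}|w_s(y')|^2\sum_x\|b_{x-y'}(\tilde b_x)^{j-2}\Psi_n\|^2 .
\]
In all cases this gives $I_2\lesssim\lambda\la r\ra^{-1/4}$. If $j=3$ and $n\ge3$, the sum over $x$ is at most $D_n^2(0)^2$, and hence $I_2\lesssim\lambda^2$. If $j=3$ and $n=1$, the term vanishes.

\medskip

{\it Three contractions.} Here $j=3$. By Young's inequality, $\|E_3(s)\Pi_n\|\le C_Sn^{1/2}\la r+s\ra^{-5/4}$. Hence $I_3\lesssim\lambda\la r\ra^{-1/4}$.

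\medskip

Adding these bounds completes the induction.
\end{proof}

\subsection{The golden rule}

\begin{lemma}\label{lm:gold}
Let $A=L_-$ or $A=L_+^*$. For $n\ne2$,
\begin{equation}\label{eq:gold}
\big\|A\Psi_{n+2}(t)-i\lambda\,\dG(\Sigma_A)\Psi_n(t)\big\|\lesssim\lambda\big(\lambda^{1/4}+\la t\ra^{-1/4}\big).
\end{equation}
If $n_0=2$, then $\|A\Psi_4(t)\|\le C\lambda$ for small $\lambda$, with $C$ independent of $\theta$, and
\begin{equation}\label{eq:gold2}
\lim_{\lambda\to0}\int_0^T\rd t\;\big\|(\partial_t-iL_0)\Psi_2(t)-i\lambda L_-\Psi_4(t)\big\|=0 .
\end{equation}
\end{lemma}

\begin{proof}
The vertex $A$ is a summable combination of operators $B_\bb^*B_\ba$, with $|\bb|=1$ and $|\ba|=3$. We use (\ref{eq:Em}) with $j=3$ and $\br=0$. For $n\ne2$, the previous proof shows that $I_0+I_1+I_2\lesssim\lambda^{3/2}$. It remains to study
\[
i\lambda\int_0^t\rd s\;B_\bb^*Z(s)E_3(s)\Psi_n(t-s).
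\]

We replace $Z(s)$ by $e^{isL_0}$, the operator $E_3(s)$ by its value $E_3^0(s)$ for $S=0$, and $\Psi_n(t-s)$ by $e^{-isL_0}\Psi_n(t)$. We have $\|(\partial_t-iL_0)\Psi_n\|\lesssim\lambda$, and the kernel of $e^{-\lambda^2sS}-1$ has $\ell^1$ norm at most $C_S\lambda^2s$. The replacements therefore change the integrand by $\lesssim\la s\ra^{-5/4}\min(1,\lambda s)$. The integral of this function over $s$ is $O(\lambda^{1/4})$. Extending the integration to infinity adds an error $\lesssim\la t\ra^{-1/4}$.

The operator $B_\bb^*e^{isL_0}E_3^0(s)e^{-isL_0}$ contains one creation and one annihilation operator. It is thus the second quantization of its restriction to $\fh$. On $\fh$, only the term with three contractions survives in $B_\ba e^{isL_0}L_+$. After summation over $\ba,\bb$, the restriction is therefore the integrand of (\ref{eq:SA}). This proves (\ref{eq:gold}).

For $n=2$ only $E_2$ and $E_3$ are present. Their bounds give
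\begin{equation}\label{eq:dom}
\|AZ(s)L_+\Psi_2(t-s)\|\le C_S\la s\ra^{-5/4}.
\end{equation}
For $s\le\lambda^{-1}$ and small $\lambda$, the kernel of $e^{-\lambda^2sS}$ has $\ell^1$ norm at most $2$, and we may replace $C_S$ by $C$. Hence $\|A\Psi_4(t)\|\le\lambda(C+C_S\lambda^{1/4})$.

Finally, let $t=\tau/\lambda^2$. By Lemma \ref{lm:coll} iv), $(\partial_t-iL_0)\Psi_2=-\lambda^2\Phi_\lambda(\cL g_\tau)+O(\lambda^4)$. Up to $O(\lambda^4)$, the vector in (\ref{eq:gold2}) is thus $\lambda^2$ times
\[
\int_0^{\tau/\lambda^2}\rd s\;L_-Z(s)L_+\Phi_\lambda(g_{\tau-\lambda^2s})-\int_0^\infty\rd s\;\Phi_\lambda(\cL_sg_\tau).
\]
This expression is bounded. It tends to zero for each $\tau>0$, by Lemma \ref{lm:coll} ii), iii), the bound (\ref{eq:dom}) and dominated convergence in $s$. Dominated convergence in $\tau$ gives (\ref{eq:gold2}).
\end{proof}

\subsection{The number of legs}

The bound $\|\Psi_n\|\lesssim1$ is too weak to justify the cutoff at $K$. We improve it by using detailed balance, which enters through the second inequality in (\ref{eq:S}).

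\begin{lemma}\label{lm:mom}
For each $q\in{\mathbb N}$ there is a constant $C_q$, independent of $\theta$, such that for small $\lambda$
\[
\sup_{t\le T}\sum_{n\le K+2}n^q\|\Psi_n(t)\|^2\le C_q .
\]
\end{lemma}

\begin{proof}
For $n\ne2$ define the loss rate $\mu_n=2\lambda^2\la\Psi_n,\dG(\re S)\Psi_n\ra$. It satisfies $0\le\mu_n\le C\lambda^2n\|\Psi_n\|^2$, with $C$ independent of $\theta$. By (\ref{eq:hier}),
\[
\partial_t\|\Psi_{n+2}\|^2=-\mu_{n+2}+2\re\la L_+^*\Psi_{n+2},i\lambda\Psi_n\ra .
\]
For $n\ne2$, (\ref{eq:gold}) and (\ref{eq:S}) show that the last term is at most $\mu_n+\epsilon(t)$, where
\[
0\le\epsilon(t)\lesssim\lambda^2\big(\lambda^{1/4}+\la t\ra^{-1/4}\big),\qquad\int_0^T\rd t\,\epsilon(t)\lesssim\lambda^{1/4}.
\]
For $n=2$ it is at most $C\lambda^2$, by Lemma \ref{lm:gold}. Also $\mu_1\le C\lambda^2$ if $n_0=1$.

Let $M_q=\sum_{n_0<n\le K+2}n^q\|\Psi_n\|^2$. Then $M_q(0)=0$, and
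\[
\begin{split}
\partial_tM_q&\le\sum_{n_0<n\le K}\big((n+2)^q-n^q\big)\mu_n+C_q\lambda^2+(K+2)^{q+1}\epsilon(t)\\
&\le C_q\lambda^2(M_q+1)+(K+2)^{q+1}\epsilon(t).
\end{split}
\]
The integral of the last term tends to zero, and Gronwall's lemma gives the claim.
\end{proof}

\subsection{The error terms}

\begin{proof}[Proof of Proposition \ref{prop:appr}]
The statements on $\Psi(0)$, $\|\Psi\|$ and $\Pi_2\Psi$ follow from the construction and from Lemma \ref{lm:mom}. Since $K\ge\sqrt\ell$, the same lemma gives, for every $p$,
\begin{equation}\label{eq:top}
\ell^p\sup_{t\le T}\|\Psi_K(t)\|\to0 .
\end{equation}

Put $Y_n=-\lambda^2\dG(S)\Psi_n-i\lambda L_-\Psi_{n+2}$ for $n\ne2$, and let $Y_2$ be the vector in (\ref{eq:gold2}). By (\ref{eq:hier}),
\begin{equation}\label{eq:res}
(\partial_t-iL)\Psi=\sum_{n\le K}Y_n+i\lambda L_-\Psi_{K+2}-i\lambda^2R\Psi-i\lambda L_+\Psi_K-i\lambda L_\circ\Psi .
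\end{equation}
We examine the five terms in turn.

\medskip

{\it First term.} By (\ref{eq:gold}) and (\ref{eq:gold2}), it equals $\lambda^2\dG(\Sigma_{L_-}-S)\sum_{n\ne2}\Psi_n$, up to an error that tends to zero in $L^1(\rd t)$. By (\ref{eq:S}) and Lemma \ref{lm:mom}, its $L^1(\rd t)$ norm is at most
\[
\theta\tau_0\sup_t\|\cN\Psi(t)\|+o(1)\le C\theta+o(1).
\]
We include it in $Y$.

\medskip

{\it Second term.} By (\ref{eq:gold}), its $L^1(\rd t)$ norm is at most $CK\sup_t\|\Psi_K\|+o(1)$. This tends to zero by (\ref{eq:top}). We include it in $Y$.

\medskip

{\it Third term.} Every vertex in $R$ has at least three annihilation operators. Thus $R\Psi_{n_0}=0$, and $\|R\Psi_n\|\lesssim D_n^3(0)\lesssim\lambda$ for $n\ge3$. The $L^1(\rd t)$ norm of the term is $\lesssim\lambda$, and we include it in $Y$.

\medskip

{\it Fourth term.} It is a summable combination of sources $B_\ba^*F$, with $|\ba|=3$, $F=\lambda B_\bb\Psi_K$ and $|\bb|=1$. We have $\|F\|_{L^2}\le CK^{1/2}\sup_t\|\Psi_K\|$. By (\ref{eq:top}), this is smaller than every inverse power of $\ell$. It is here that Proposition \ref{prop:smooth} is essential.

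\medskip

{\it Fifth term.} We have $L_\circ\Psi_1=0$. By Lemma \ref{lm:coll} iv), $\lambda L_\circ\Psi_2$ is $O(\lambda^3)$, and we include it in $Y$. For the higher components we set $s_0=\lambda^{-1/(6d+8)}$ and write
\[
\Psi_{n+2}(t)=1_{t>s_0}\,Z(s_0)\Psi_{n+2}(t-s_0)+i\lambda\int_0^{\min(t,s_0)}\rd s\;Z(s)L_+\Psi_n(t-s).
\]
By Lemma \ref{lm:meet}, the operator $\lambda L_\circ$ maps the first part to a vector of norm
\[
\lesssim\lambda D_{n+2}^2(s_0)\lesssim\lambda^2s_0^{-1/8}.
\]
Its $L^1(\rd t)$ norm tends to zero, and we include it in $Y$.

In the second part we expand the three created legs in the basis $e_\alpha$. By the $\ell^1$ bound of Lemma \ref{lm:disp},
\[
Z(s)L_+\Psi_n(t-s)=\sum_{|\ba|=3}B_\ba^*G_\ba,\qquad\sum_\ba\sup_t\|G_\ba\|\lesssim\la s\ra^{3d+3}.
\]
We then write $L_\circ B_\ba^*G_\ba=B_\ba^*L_\circ G_\ba+[L_\circ,B_\ba^*]G_\ba$. In the commutator, one or two annihilation operators of $L_\circ$ are contracted with $B_\ba^*$. This fixes the position of the vertex relative to $x$, and at least three creation operators remain. Hence the commutator is a summable combination of terms $B_{\ba'}^*G'$, with $|\ba'|=3$ and $\|G'\|\le CK\|G_\ba\|$.

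The second part therefore contributes sources $B_\ba^*F_\ba$ with
\[
\sum_\ba\|F_\ba\|_{L^2}\lesssim\lambda^2s_0^{3d+4}\,T^{1/2}\lesssim\lambda^{1/2}.
\]
This is again smaller than every inverse power of $\ell$. All sources have at most $K\le\ell$ legs.

\medskip

For $n_0=1$, every estimate depends on $f$ only through $\|f\|$. The proposition is proved.
\end{proof}

\appendix

\section{Cluster properties of the Gibbs state}

The following static estimate is a standard application of the loop expansion \cite{G,U}. We include the argument in order to exhibit the dependence on $\lambda$.

\begin{lemma}\label{lm:cluster}
Let $\beta\ge0$, $0<z<1$, and let $\lambda$ be small. The series $\kappa_\Lambda$ of (\ref{eq:E}) has the form
\[
\kappa_\Lambda(u,v)=\sum_{m\ge1}\;\sum_{{\bf x},{\bf y}\in\Lambda^m}k_{\Lambda,m}({\bf x},{\bf y})\prod_{i=1}^mu_{x_i}v_{y_i}.
\]
The kernels $k_{\Lambda,m}$ converge pointwise, as $\Lambda\nearrow\bZ^d$, to translation invariant kernels. They are bounded by translation invariant functions $\bar k_m$ with
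\[
\sum_{{\bf x},{\bf y}:\;x_1=0}\bar k_m({\bf x},{\bf y})\le C^m\lambda^{m-1}.
\]
The limit $\gamma_\lambda$ of $k_{\Lambda,1}$ is real and even, and it satisfies (\ref{eq:gl}).
\end{lemma}

\begin{proof}
Let $P^s_{xy}$ be the unnormalized law of the random walk with generator $\Delta$ that goes from $x$ to $y$ in time $s$. We use two kinds of paths, both of duration $j\beta$ with $j\ge1$ and both restricted to $\Lambda$. Loops have the measure $\sum_{x,j}j^{-1}z^jP^{j\beta}_{xx}$, and open paths have the measure $\sum_{x,y,j}u_xv_yz^jP^{j\beta}_{xy}$. Two paths $\eta,\eta'$ interact through
\[
I(\eta,\eta')=\sum_{i<j}\sum_{i'<j'}\int_0^\beta\rd s\;1\big[\eta(i\beta+s)=\eta'(i'\beta+s)\big]\ge0,
\]
where $i,i'$ start from zero. Each path also carries a self-interaction weight between $e^{-\lambda\beta j^2}$ and $1$.

By the Feynman-Kac formula \cite{G}, ${\rm Tr}\,z^{N_\Lambda}e^{-\beta H_\Lambda}E(u,v)$ is the grand canonical partition function of this gas of paths, with pair potential $\lambda I$. Its logarithm is the Mayer series, whose $n$-th term is $1/n!$ times the integral of the Ursell function of $n$ paths. The series $\kappa_\Lambda$ consists of the terms with at least one open path, and the coefficient $k_{\Lambda,m}$ of those with exactly $m$ open paths.

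For a non-negative pair potential, Penrose's inequality \cite{Pe} bounds the absolute value of the Ursell function by
\[
\sum_{\cal T}\prod_{\{i,i'\}\in{\cal T}}\lambda I(\eta_i,\eta_{i'}),
\]
where the sum is over all trees on $n$ labelled vertices. We define $\bar k_m$ by inserting this bound, dropping the self-interactions and removing the restriction to $\Lambda$.

We fix the starting point of one open path and sum over the translations of the other paths along the tree, using $\sum_xI(\eta,\eta'+x)=\beta jj'$. For $n\ge2$, a tree with degrees $d_1,\dots,d_n$ contributes at most
\[
(\lambda\beta)^{n-1}\prod_i\sum_jz^jj^{d_i}\le C^n\lambda^{n-1}\prod_id_i! .
\]
There are $(n-2)!/\prod_i(d_i-1)!$ such trees, and $\sum_id_i=2n-2$. The sum over all trees is thus at most $n!\,C^n\lambda^{n-1}$, which also covers $n=1$. Consequently
\[
\sum_{x_1=0}\bar k_m\le\sum_{n\ge m}\binom nmC^n\lambda^{n-1}\le C^m\lambda^{m-1},
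\]
with a larger constant in the last expression. The pointwise convergence follows by dominated convergence. The limit is real, and it inherits the translation and reflection symmetries of the walk.

For $m=1$, the term $n=1$ without self-interaction is $\sum_jz^je^{j\beta\Delta}=\gamma$. The self-interaction and the terms with $n\ge2$ contribute $O(\lambda)$ in $\ell^1$. The mean displacement of the open path is at most $Cj$, so a factor $|x-y|$ only raises one exponent $d_i$ by one. This proves (\ref{eq:gl}).
\end{proof}

\end{document}
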